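\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.05in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BF}{\mathbb F}
\newcommand{\Exp}{\mathbb E}
\newcommand{\CO}{\mathcal O}
\newcommand{\CV}{\mathcal V}
\newcommand{\CX}{\mathcal X}
\newcommand{\CD}{\mathcal D}
\newcommand{\CN}{\mathcal N}
\newcommand{\sK}{\mathsf K}
\newcommand{\Nm}{\mathrm N}
\newcommand{\ind}{\mathbf 1}
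\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\bA}{\mathbf A}
\newcommand{\bF}{\mathbf F}
\newcommand{\bH}{\mathbf H}
\newcommand{\bY}{\mathbf Y}
\newcommand{\gb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\pairs}{pairs}

\title[Selmer groups of curves with full $3$- or $5$-torsion]
{The Poonen--Rains distribution for elliptic curves with full rational
$3$- or $5$-torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

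\begin{document}

\begin{abstract}
Let $p\in\{3,5\}$ and let $K$ be a number field containing the $p$-th roots
of unity. For $p=5$ we impose a mild condition on $K$, which
$\BQ(\zeta_5)$ satisfies. We prove that, as $E$ ranges over the elliptic
curves with $E[p]\subseteq E(K)$, ordered by height, $\dim\Sel_pE-2$ has the
distribution predicted by Poonen and Rains. In particular, at least $31.9\%$
of the Hesse cubics over $\BQ(\sqrt{-3})$ have rank zero. Without the
condition on $K$, the limit exists and is a finite mixture of translates of
the same distribution.

The Selmer group is the radical of a matrix of power residue symbols, whose
entries between large primes cannot be estimated by a sieve. We arrange the
curves in systems in which these entries are shared by many curves, and show
that the coranks within a system are too independent to be biased by them.
\end{abstract}

\maketitle

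\section{Introduction}

\subsection{Motivation}

Poonen and Rains \cite{PR} conjectured that, when the elliptic curves over a
global field are ordered by height, the $p$-Selmer group has dimension $s$
with probability
\begin{equation}\label{eq:PR}
 \pi_p(s)=\prod_{j\ge0}(1+p^{-j})^{-1}\prod_{j=1}^{s}\frac{p}{p^j-1}.
\end{equation}
The geometry of numbers confirms the predicted average size for $p\le5$; see
\cite{BSW}. Over number fields, entire distributions have been determined in
twist families, where the $j$-invariant is fixed. For $p=2$ this is the work of
Heath-Brown, Swinnerton-Dyer, Kane and Smith \cite{HB,SD,Kane,Smith}. For
the twists of a curve with full rational $2$-torsion and no rational cyclic
$4$-isogeny, the answer is $\pi_2$ shifted by the two dimensions that come
from torsion. For odd $p$, Klagsbrun--Mazur--Rubin \cite{KMR} treat twists of
a fixed Galois module in a nonstandard ordering, and Koymans--Smith
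\cite{KScubes} treat cubic twists of curves with $j=0$.

The odd counterpart of full $2$-torsion is the condition
$E[p]\subseteq E(K)$. It forces $\mu_p\subseteq K$, and by Faltings' theorem
it defines an infinite family only for $p=3$ and $p=5$. These two families are
the Hesse pencil and Klein's icosahedral pencil, and the $j$-invariant varies
in both. As in Fisher's descents \cite{Fisher}, the Selmer group is governed
by the $p$-th power residue symbols between the bad primes.

The bad primes divide $4$ or $12$ linear forms in only two variables, and this
is the obstacle. A sieve describes the primes below a small power of the
height. It says nothing about the symbols between the remaining primes, and
one such symbol can change the Selmer rank. Koymans--Pagano--Sofos \cite{KPS}
and Koymans--Smith \cite{KS} leave these symbols uncontrolled, and obtain
orders of magnitude. The closest result to ours concerns the curves over $\BQ$
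with $E[3]\cong\BZ/3\BZ\oplus\mu_3$: by \cite{KS}, those with
$\dim\Sel_3E\ge s$ have upper density at most $s^{-cs}$. Over fields
containing $\mu_p$ we determine the exact densities. We know of no earlier
determination of the distribution of $\Sel_p$, for an odd prime $p$, in a
non-isotrivial family of elliptic curves over a number field ordered by
height.

\subsection{Main results}

Throughout, $p\in\{3,5\}$ and $K$ is a number field containing a primitive
$p$-th root of unity $\zeta$. Let $\mathcal F_p(B)$ be the set of
$K$-isomorphism classes of elliptic curves $E/K$ with $E[p]\subseteq E(K)$
whose $j$-invariant has Weil height at most $B$. For $p=5$, consider the
condition
\begin{equation}\label{eq:hyp}
 \zeta\,(\zeta+\zeta^{-1})^i\notin K^{\times5}\qquad(0\le i\le4).
\end{equation}
It holds whenever $5\nmid[K:\BQ(\zeta)]$.

\begin{theorem}\label{thm:main}
Suppose that $p=3$, or that $p=5$ and \eqref{eq:hyp} holds. For every
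$s\ge0$,
\[
 \lim_{B\to\infty}
 \frac{\#\{E\in\mathcal F_p(B):\dim_{\BF_p}\Sel_p(E/K)=s+2\}}
      {\#\mathcal F_p(B)}=\pi_p(s).
\]
\end{theorem}

The rank of $E(K)$ is at most $\dim\Sel_p(E/K)-2$. Evaluating $\pi_p(0)$ and
$\pi_p(1)$ therefore gives the following bounds.

\begin{corollary}
Under the same hypotheses, the curves of rank $0$ have lower density at least
$0.319$ for $p=3$ and $0.396$ for $p=5$. The curves of rank at most $1$ have
lower density at least $0.798$ for $p=3$ and $0.892$ for $p=5$.
\end{corollary}

Theorem~\ref{thm:main} is a case of a statement valid for every $K$. Identify
the modular curve $X(p)$ with $\mathbb P^1$, and write $E_x$ for the curve
attached to $x\in K^2$ when $x$ does not represent a cusp.
Section~\ref{ssec:constant} defines a finite group of \emph{constant}
cohomology classes, which exist over the whole family. Let $\sigma(x)$ be the
dimension of the subgroup that specializes into $\Sel_pE_x$. The function
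$\sigma$ is determined by local conditions at finitely many primes, and it
equals $2$ under the hypotheses of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:general}
Let $\Omega\subset(K\otimes\mathbb R)^2$ be a box with nonempty interior. Let
$x$ range over the points of $\CO_K^2\cap X\Omega$ in a fixed congruence
class. As $X\to\infty$, the distribution of
\[
 s(x):=\dim\Sel_p(E_x/K)-\sigma(x)
\]
converges to $\pi_p$. The same holds when the points of $X(p)(K)$ are ordered
by the height of the $j$-invariant.
\end{theorem}

\subsection{Proof strategy and random-matrix results}

Let $L_1,\dots,L_n$ be the linear forms that vanish at the cusps. We never
prove that the symbols between large primes of $L_i(x)$ and $L_j(x)$ are
equidistributed. We use only that each of them depends on just two of the $n$
values.

First we write $L_i(x)=\kappa_iM_{g_i}(v)$. Here the $\kappa_i$ have bounded
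height, $v$ is a new integral point, and $g=(g_1,\dots,g_n)$ selects $n$
members of a fixed list of linear forms. One point $v$ then carries many
curves, indexed by tuples $g$. By using changes of variables with highly
composite determinants, we make the number of tuples much larger than the
number of pairs $\{g_i,g_j\}$ that occur in them.

Next we show that the symbols at primes in a suitable middle range are close
enough to uniform, jointly for all forms in the list. This leads to a random
model with one alternating matrix for each $g$, in which two matrices share a
block whenever their tuples share a pair. Theorem~\ref{thm:rmt} shows that the
coranks are nevertheless asymptotically independent, whatever the uncontrolled
entries may be. A bias therefore has probability exponentially small in the
number of tuples. The number of choices for the uncontrolled entries is only
exponential in the number of pairs, so a union bound removes them.

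Several ingredients are borrowed. The description by Lagrangian subspaces is
that of \cite{PR}. The expansion of moments as sums over labellings goes back
to Heath-Brown \cite{HB}. We pass from mixed moments to a joint distribution
by the truncated Gaussian-binomial inversion of Xu and Zhu \cite{XZ}. The
analytic estimates use Gowers' box norms, as in \cite{GT}, and the insertion
of a small prime factor, as in \cite{Katai}. Playing a concentration
inequality against a source of small entropy is an idea of Tao \cite{Tao}.
Parity is handled by a theorem of Sun \cite{Sun}.

\subsection{Organization of the paper}

Section~\ref{sec:descent} presents the Selmer group as the radical of an
alternating form and bounds the constant classes. Section~\ref{sec:arith}
constructs the systems of linear forms and studies their residue symbols.
Section~\ref{sec:rmt} proves the independence of the coranks.
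Section~\ref{sec:proof} combines these results.

\section{Descent and constant classes}\label{sec:descent}

This section is algebraic. Put $\CO=\CO_K$ and $m=[K:\BQ]$; the field $K$ is
totally complex. Let $V=\BF_p^2$, with determinant form $\omega$. We identify
$\mu_p$ with $\BF_p$, write $\sK=K^\times/K^{\times p}$ additively, and put
$\psi(a)=e^{2\pi ia/p}$.

\subsection{Local conditions and residue symbols}

We recall some standard facts \cite{KM}. The curve $X(p)$, which classifies
symplectic isomorphisms $V\to E[p]$, is $\mathbb P^1$ over $K$. It has
$n=(p^2-1)/2$ cusps, all rational. At the $i$-th cusp the universal curve is a
Tate curve whose parameter is the $p$-th power of a uniformizer. Its subgroup
$\mu_p$ is a line $\BF_pe_i\subset V$, and each of the $p+1$ lines occurs for
$(p-1)/2$ cusps. Put $\omega_{ij}=\omega(e_i,e_j)$. Let
$L_i=a_ix_1+b_ix_2$ be an integral form vanishing at the $i$-th cusp, and let
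$k_i=(-b_i,a_i)$.

Fix a finite set $S$ of primes, containing those above $p$, such that $\CO_S$
is principal, the preceding description holds over $\CO_S$, and $L_i(k_j)$ is
an $S$-unit for $i\ne j$. A prime $\fp\notin S$ is \emph{bad of colour $i$}
for $x$ if $x$ reduces to the $i$-th cusp modulo $\fp$. We have
$H^1(K,E_x[p])=\sK\otimes V$. By Tate's uniformization, the Selmer condition
at such a prime is $(K_\fp^\times/K_\fp^{\times p})\otimes e_i$. At the other
primes outside $S$ it is the unramified condition.

Put $\sK_S=\prod_{\fp\in S}K_\fp^\times/K_\fp^{\times p}$, and let $\fs$ be
an ideal supported on $S$ such that the elements congruent to $1$ modulo $\fs$
vanish in $\sK_S$. The Hilbert symbol $(\ ,\ )_\fp$, tensored with $\omega$,
is a symmetric pairing $\langle\ ,\ \rangle_\fp$. By Tate duality, the Selmer
conditions at $S$ form a Lagrangian subspace $W(x)\subset\sK_S\otimes V$. It
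is a locally constant function of $x$ in the $S$-adic topology, away from the
cusps. Indeed, local points extend to neighbouring fibres with the same Kummer
class, and $\dim W(x)$ is fixed.

By class field theory, $U=\CO_S^\times/\CO_S^{\times p}$ embeds in $\sK_S$ as
a Lagrangian subspace for the Hilbert symbol. Fix a Lagrangian complement
$U'$. Each prime $\fp\notin S$ has a generator $\varpi_\fp$ in $\CO_S$, unique
in $\sK$, whose image in $\sK_S$ lies in $U'$. Thus
$\sK=U\oplus\bigoplus_\fp\BF_p\varpi_\fp$. For $\fp,\fq\notin S$ and
$\alpha\in\sK$, put
\[
 [\alpha/\fq]=(\alpha,\varpi_\fq)_\fq,\qquad a(\fp,\fq)=[\varpi_\fp/\fq].
\]
If $\alpha$ is a unit at $\fq$, then $[\alpha/\fq]$ is the power residue
symbol, up to a fixed sign. Since $U'$ is isotropic, reciprocity gives
$a(\fp,\fq)=a(\fq,\fp)$. We extend $\varpi$ and $a$ additively to ideals prime
to $S$.

\subsection{The alternating form}

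Let $\overline W$ be the projection of $W=W(x)$ to $U\otimes V$ along
$U'\otimes V$. Write $i(\fp)$ for the colour of a bad prime, and put
\[
 \Xi(x)=\overline W\oplus\bigoplus_{\fp\text{ bad}}
        \BF_p\,\varpi_\fp\otimes e_{i(\fp)}\subset\sK\otimes V.
\]

\begin{proposition}\label{prop:form}
The group $\Sel_pE_x$ is the radical of an alternating form $B$ on $\Xi(x)$.
The restriction of $B$ to $\overline W$ depends only on $W$, and
\begin{equation}\label{eq:B}
 B(\xi,\varpi_\fq\otimes e_j)=[\omega(\xi,e_j)/\fq]
\end{equation}
for $\fq$ bad of colour $j$. In particular,
$B(\varpi_\fp\otimes e_i,\varpi_\fq\otimes e_j)=\omega_{ij}\,a(\fp,\fq)$.
\end{proposition}

\begin{proof}
For $u,u'\in\overline W$, with lifts $w,w'\in W$, set
$B(u,u')=\langle u,w'\rangle_S$. Since $W$, $U\otimes V$ and $U'\otimes V$ are
isotropic, $\langle u,w'\rangle_S+\langle w,u'\rangle_S=0$. Hence this is well
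defined and alternating. By the symmetry of $a$, formula \eqref{eq:B} extends
it to an alternating form on $\Xi(x)$. Reciprocity gives
\[
 B(\varpi_\fq\otimes e_j,u')=-\langle\varpi_\fq\otimes e_j,u'\rangle_\fq
 =\langle\varpi_\fq\otimes e_j,u'\rangle_S
 =\langle\varpi_\fq\otimes e_j,w'\rangle_S .
\]
So $B(\xi,u')=\langle\xi,w'\rangle_S$ for all $\xi$, and $\xi$ is orthogonal
to $\overline W$ exactly when it satisfies the conditions at $S$. The class
$\omega(\xi,e_j)$ is a unit at $\fq$, so the vanishing of \eqref{eq:B} is the
condition at $\fq$. Finally, every Selmer class lies in $\Xi(x)$.
\end{proof}

\subsection{Constant classes}\label{ssec:constant}

For $\eta\in\sK\otimes V$ and $\gamma\in\BF_p^n$, define
\[
 \xi_{\eta,\gamma}(x)=\eta+\sum_i\gamma_i\,L_i(x)\otimes e_i,\qquad
 \beta_j(\eta,\gamma)=\omega(\eta,e_j)+\sum_{i\ne j}\gamma_i\omega_{ij}\,L_i(k_j),
\]
where the values of the $L_i$ are read in $\sK$.

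\begin{definition}
The group $\CN$ of \emph{constant classes} consists of the pairs
$(\eta,\gamma)$ with $\sum_i\gamma_ie_i=0$ and $\beta_j(\eta,\gamma)=0$ for
all $j$. We put
$\sigma(x)=\dim\{(\eta,\gamma)\in\CN:\xi_{\eta,\gamma}(x)\in\Sel_pE_x\}$.
\end{definition}

A constant class is determined by $\gamma$, so $\dim\CN\le n-2$. We assume
from now on that $S$ contains the supports of the finitely many $\eta$ that
occur.

Suppose that $\eta$ is a unit at $\fq\notin S$ and that
$x\equiv\lambda k_j\pmod\fq$ with $\lambda$ a unit. Then
\begin{equation}\label{eq:local}
 [\omega(\xi_{\eta,\gamma}(x),e_j)/\fq]
 =[\beta_j(\eta,\gamma)/\fq]+\omega\Bigl(\sum_i\gamma_ie_i,e_j\Bigr)[\lambda/\fq].
\end{equation}
Thus constant classes satisfy all Selmer conditions outside $S$, and $\sigma$
is $S$-adically locally constant away from the cusps.

\begin{proposition}\label{prop:constant}
One has $2\le\sigma(x)\le n-2$. Under the hypotheses of
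Theorem~\ref{thm:main}, $\sigma(x)=2$.
\end{proposition}

\begin{proof}
The Kummer class of $P\in V$ on the generic fibre is unramified away from the
cusps. It therefore has the form $\eta+\sum L_i\otimes y_i$ with
$\sum y_i=0$. The Tate curve at the $j$-th cusp shows that $y_j=\gamma_je_j$,
that $\beta_j=0$, and that $\gamma_j\ne0$ when $P\notin\BF_pe_j$. This embeds
$V$ in $\CN$, and these classes always specialize into the Selmer group. The
inequalities follow, and they settle the case $p=3$.

Let $p=5$. We show that $\dim\CN\le2$. In Klein's coordinate \cite{Klein} the
cusps are the vertices
\[
 0,\quad\infty,\quad t_k=\zeta^k(\zeta+\zeta^4),\quad
 t'_k=\zeta^k(\zeta^2+\zeta^3)\qquad(k\in\BF_5)
\]
of an icosahedron. Antipodal cusps have the same stabilizer in
$\mathrm{PSL}_2(\BF_5)$, hence the same line, and $t\mapsto\zeta t$ acts as a
unipotent element. In a suitable basis of $V$ we may therefore take $e=(1,0)$
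at $0$ and $\infty$, and $e=(k,1)$ at $t_k$ and $t'_k$. Rescaling the $L_i$
and $\omega$ does not affect $\dim\CN$, so we use the forms $x_2$ and
$x_1-tx_2$.

By \eqref{eq:hyp} there is a homomorphism $\phi:\sK\to\BF_5$ with
$\phi(\zeta)=1$ and $\phi(\zeta+\zeta^4)=0$. Since
$(\zeta+\zeta^4)(\zeta^2+\zeta^3)=-1$, we have $\phi(t_k)=\phi(t'_k)=k$. Also
$c=\phi(\zeta^d-\zeta^{-d})$ is independent of $d\ne0$. We use the identities
\[
 1-\zeta^d=-\zeta^{3d}(\zeta^{3d}-\zeta^{-3d}),\qquad
 t_0-t'_1=\zeta-\zeta^3,\qquad t_0-t'_2=\zeta-1
\]
and their complex conjugates. For $d=k-l\ne0$ they give
\begin{gather*}
 \phi(t_l-t_k)=\phi(t'_l-t'_k)=c+l+3d,\\
 \phi(t_l-t'_k)=c+l+3d-d^3,\qquad \phi(t'_l-t_k)=c+l+3d+d^3.
\end{gather*}

Take a constant class, with coefficients $\gamma_*$ at $0$, $\gamma_k$ at
$t_k$ and $\gamma'_k$ at $t'_k$. Put $s_k=\gamma_k+\gamma'_k$. The relation
$\sum\gamma_ie_i=0$ gives $\sum s_k=0$ and determines the coefficient at
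$\infty$. The condition at $\infty$ gives $\eta=u\otimes(1,0)$, and the
condition at $0$ then gives $\sum ks_k=0$. Put $c'=\phi(u)+3\sum k^2s_k$.
Applying $\phi$ to the conditions at $t_l$ and $t'_l$ yields
\[
 c'+\gamma_*l-\sum_{k\ne l}\gamma'_k=0,\qquad
 c'+\gamma_*l+\sum_{k\ne l}\gamma_k=0 .
\]
So $\gamma_l$ and $\gamma'_l$ are affine functions of $l$, and their sums over
$\BF_5$ vanish. It follows that $\gamma_l=-\gamma'_l=c'+\gamma_*l$. The class
is thus determined by $c'$ and $\gamma_*$.
\end{proof}

\section{From the arithmetic family to coupled matrices}\label{sec:arith}

We now group the curves into systems and estimate the residue symbols within a
system. Write $|\cdot|$ for the largest absolute value of a coordinate under
the embeddings of $K$. An ideal $\fa$ has a $\BZ$-basis of size
$\asymp\Nm\fa^{1/m}$. A principal ideal has a \emph{balanced} generator, all
of whose conjugates have this size, and it has $O(1)$ of them.

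Fix a box $\Omega$ and a class $x_0\bmod\fn$ on which $W$ and $\sigma$ are
constant, and put
\[
 \CX=\{x\in\CO^2\cap X\Omega:x\equiv x_0\bmod\fn\}.
\]
A large parameter $y$ is kept fixed while $X\to\infty$.

\subsection{Systems of linear forms with few pairs}

Let $b\ge1$ be an integer, to be chosen in terms of $K$. Let $\mathcal P_y$ be
the set of principal primes with norm in $(y^{1/2},y]$. Call $x$
\emph{$y$-rich} if no prime of $\mathcal P_y$ divides both coordinates and
each $L_i(x)$ is divisible by at least $b$ primes of $\mathcal P_y$. Let
$\CX'\subseteq\CX$ be a set of $y$-rich points defined by congruence
conditions modulo $P(y)=\prod_{\Nm\fp\le y}\fp$.

Let $\CD$ contain one balanced generator for each squarefree product of primes
of $\mathcal P_y$, so that $\log\#\CD\asymp y/\log y$. For $x\in\CX'$, choose
$d_i\in\CD$ dividing $L_i(x)$ and having exactly $b$ prime factors. The choice
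is to depend only on $x\bmod P(y)$. The $d_i$ are pairwise coprime. Call
$(x,D)\in\CX'\times\CD$ \emph{admissible} if $d_1\cdots d_n\mid D$. Every $x$
lies in exactly $2^{-nb}\#\CD$ admissible pairs.

For a function $\theta$ on $n$-tuples, let $\pairs(\theta)$ be the number of
two-element sets that occur in some tuple in its support.

\begin{proposition}\label{prop:systems}
There is a constant $C=C(K)\ge8$, independent of $b$, with the following
property. For large $y$ and $X$, all but $O(y^{-1}X^{2m}\#\CD)$ admissible
pairs fall into $O(y)$ classes. To each class belong a ball
$\CV=\{v\in\CO^2:|v|\le R\}$, pairwise nonproportional integral linear forms
$(M_j)_{j\in J}$ independent of $X$, and a map
$(x,D)\mapsto(v,g)\in\CV\times J^n$, with these properties.
\begin{enumerate}[\upshape(i)]
\item The coefficients of the $M_j$, the number $\#J$, and $(R/X)^{\pm1}$ are
at most $e^{O(y)}$. Moreover $\#\CV\cdot\#J\le y^CX^{2m}$.
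\item One has $L_i(x)=\kappa_iM_{g_i}(v)$, where the $\kappa_i$ lie in a
finite subset of $K^\times$ independent of $X$, and $g$ determines
$(\kappa_1:\dots:\kappa_n)$. The entries of $g$ are distinct.
\item The number $\theta_v(g)$ of preimages of $(v,g)$ is at most $y^C$. As
$v$ varies, at most $\exp(y^C)$ functions $\theta_v$ occur.
\item $\sum_{v\in\CV}\pairs(\theta_v)\le y^{C-b}X^{2m}\#\CD$.
\end{enumerate}
\end{proposition}

\begin{proof}
The exponents $O(1)$ in this proof depend only on $K$. Put
$\Delta=\Nm D^{1/2m}$ and
\[
 \Lambda(x,D)=\{\text{rows }\ell\in\CO^2:\ell x\equiv0\bmod D\}.
\]
This lattice has index $\Delta^{2m}$. Discard $(x,D)$ if the lattice has a
nonzero vector with $|\ell|<\Delta/y$. A given $\ell$ annihilates a proportion
$\Nm\gcd(\ell,D)/\Nm D$ of the classes $x\bmod D$. For each $D$, the discarded
proportion of these classes is therefore
\[
 \ll\sum_{\fg\mid D}\frac{\Nm\fg}{\Nm D}\cdot\frac{(\Delta/y)^{2m}}{\Nm\fg^2}\ll y^{-1}.
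\]
Sort the remaining pairs by the dyadic size of $\Delta$.

By Minkowski's second theorem, $\Lambda(x,D)$ contains two $K$-independent
rows of size at most $y^{O(1)}\Delta$. Choose them in terms of $D$ and
$x\bmod D$, and let $h$ be the matrix that they form. Then $q=\det(h)/D$ is a
nonzero element of $\CO$ of size $y^{O(1)}$. Set
\[
 v=hx/D\in\CO^2,\qquad\text{so that}\qquad x=q^{-1}\adj(h)v .
\]
Take $R=y^{O(1)}X/\Delta$. Let the $M_j$ represent the proportionality classes
of nonzero integral forms of size at most $y^{O(1)}\Delta$, and let $M_{g_i}$
represent $L_i\circ\adj(h)$. This gives (i). Since $n\ge3$, the tuple $g$
determines $h$ up to a scalar, which gives (ii).

If two preimages of $(v,g)$ have the same $q$, then $h'=ch$ and $D'=c^2D$.
As $D$ and $D'$ are squarefree, $D'=D$ and $c=\pm1$. This bounds $\theta_v$.
Whether $(v,h,D)$ comes from a retained pair is decided by
$v\bmod q\fn P(y)$ and by the position of $v$ relative to $4m$ real
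hyperplanes. The product of all possible moduli has norm $\exp(y^{O(1)})$, and
there are $e^{O(y)}$ hyperplanes in all. This proves (iii).

For (iv), fix $i\ne j$. Let $P$ be the matrix with rows $L_i,L_j$, and let
$c_1,c_2$ be the columns of $h\adj(P)$. Then
$L_i(x)c_1+L_j(x)c_2=\det(P)Dv$. Reducing modulo $d_i$ and $d_j$ shows that
$d_i\mid c_2$ and $d_j\mid c_1$. Put
\[
 \alpha_i=L_i(x)/d_i,\quad\alpha_j=L_j(x)/d_j,\quad
 D'=D/(d_id_j),\quad c_1'=c_1/d_j,\quad c_2'=c_2/d_i .
\]
Then $\alpha_ic_1'+\alpha_jc_2'=\det(P)D'v$. The forms $M_{g_i}$ and $M_{g_j}$
vanish at $c_2'$ and $c_1'$, respectively. So these five quantities determine
$(v,g_i,g_j)$.

Fix the dyadic sizes of $d_i$ and $d_j$, in $O_b(\log^2y)$ ways. Since
$\Nm(d_id_j)\ge y^b$, there are $O(y^{-b}X^{2m})$ choices for
$(\alpha_i,\alpha_j)$. There are $O(\#\CD)$ choices for $D'$. Given these, fix
one pair $(x,D)$ that realizes them. Every possible row $(c,c')$ of the matrix
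$(c_1'\ c_2')$ satisfies $c\alpha_i+c'\alpha_j\equiv0\bmod D'$. Hence
$cd_jL_i+c'd_iL_j$ is a vector of this one lattice $\Lambda(x,D)$, of size at
most $y^{O(1)}\Delta$. The lattice has no vector shorter than $\Delta/y$, so
it has only $y^{O(1)}$ such vectors. This proves (iv).
\end{proof}

\subsection{Two estimates}

Until the end of Section~\ref{ssec:symbols}, fix one class, with its ball
$\CV$ and forms $M_j$. Implied constants and exponents $c>0$ may now depend on
$y$, except in the notation $e^{O(y)}$. Put
\[
 r=\log\log X,\quad\varepsilon=e^{-y^2},\qquad
 w=\exp(r^4),\quad z_0=X^{1/r},\quad z_1=X^{\varepsilon^2},\quad z_2=X^{\varepsilon}.
\]
A prime is \emph{active} if its norm lies in $(w,z_0]$. It is \emph{small} if
its norm is at most $z_1$, and \emph{big} otherwise. A big prime is
\emph{huge} if its norm exceeds $z_2$.

Counting the generators of an ideal $\fa\ne0$ that have bounded size gives
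\begin{equation}\label{eq:values}
 \#\{v\in\CV:(M_j(v))=\fa\}\le e^{O(y)}\,\#\CV\,(X^m\Nm\fa)^{-1/2},
\end{equation}
and the set is empty unless $\Nm\fa\le e^{O(y)}X^m$. By H\"older's inequality,
every fixed power of the divisor function of $\prod_jM_j(v)$ therefore has
mean $(\log X)^{O(1)}$ on the points where the product is nonzero. Each
lattice $\Lambda$ used below contains $\fg\CO^2$ for an ideal with
$\Nm\fg\le X^{m-c}$, so the product is nonzero at almost all points of
$\CV\cap\Lambda$. Consequently
\begin{equation}\label{eq:lattices}
 \sum_\Lambda\#(\CV\cap\Lambda)\ll(\log X)^{O(1)}\#\CV
\end{equation}
when $\Lambda$ is indexed by boundedly many ideals that are required to divide
the $M_j(v)$.

\begin{lemma}\label{lem:bilinear}
Let $e\in\BF_p^\times$. Let $\alpha_\fp,\beta_\fq$ be bounded by $1$ and
supported on primes with norm in $(w,X]$. Then
\[
 \sum_{\fp,\fq}\frac{\alpha_\fp\beta_\fq\,\psi(e\,a(\fp,\fq))}{\Nm\fp\,\Nm\fq}\ll w^{-c}.
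\]
\end{lemma}

\begin{proof}
This is a standard argument; compare \cite[\S5]{FIMR}. The diagonal is
$O(1/w)$. By symmetry, it is enough to bound the unweighted sum $\Sigma$ over
dyadic ranges $\Nm\fp\asymp P\le Q\asymp\Nm\fq$. The function
$\chi_\fp=\psi(e\,a(\fp,\cdot))$ is a ray class character modulo $\fp\fs$ that
is ramified at $\fp$. Counting ideals in ray classes gives
$\sum_{\Nm\fa\le T}\chi_\fp\overline{\chi_{\fp'}}(\fa)\ll P^{O(1)}T^{1-1/m}$
for $\fp\ne\fp'$. Apply H\"older's inequality in $\fp$, and then
Cauchy--Schwarz in the product of $k$ primes $\fq$. We get
\[
 |\Sigma|^k\ll P^{k-1}Q^{k/2}\bigl(PQ^k+P^{O(1)}Q^{k-k/m}\bigr)^{1/2}
 \ll P^{k-1/2}Q^k
\]
when $k$ is large in terms of $K$.
\end{proof}

For a function $F$ on a finite product set $\mathcal H^I$, the box norm is
defined by
\[
 \|F\|_\square^{2^{\#I}}=\Exp_{h^0,h^1\in\mathcal H^I}
 \prod_{\iota\in\{0,1\}^I}\mathcal C^{|\iota|}F\bigl((h_j^{\iota_j})_{j\in I}\bigr),
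\]
where $\mathcal C$ is complex conjugation. Fix nonzero vectors $u_j\in\CO^2$
with $M_j(u_j)=0$.

\begin{lemma}\label{lem:box}
Let $\fg\CO^2\subseteq\Lambda\subseteq\CO^2$ with $\Nm\fg\le X^{m-c_0}$, and
put $\mathcal H=\{h\in\fg:|h|\le X^{1-c_0/2m}\}$. Let $\mathcal R$ be
$\CV\cap\Lambda$, or its subset defined by one inequality $|\Nm M_l(v)|>T$.
Let $I\subseteq J$ be nonempty. Suppose that $\varphi:\Lambda\to\mathbb C$ is
bounded by $X^{o(1)}$ and that, for each $v\in\Lambda$, the function
$h\mapsto\varphi(v+\sum_{j\in I}h_ju_j)$ has box norm at most $\delta$. Then,
for all functions $G_j$ bounded by $1$,
\[
 \sum_{v\in\mathcal R}\varphi(v)\prod_{j\in I}G_j(M_j(v))
 \ll(\delta+X^{-c})\,\#(\CV\cap\Lambda).
\]
\end{lemma}

\begin{proof}
The set $\mathcal R$ is cut out by a semialgebraic region of bounded
complexity, and $\Lambda$ has a fundamental cell of diameter
$O(X^{1-c_0/m})$. Translation by $\sum h_ju_j$ thus changes $\mathcal R$ by
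$O(X^{-c_0/2m})\#(\CV\cap\Lambda)$ points. Average over these translations.
For fixed $v$, the factor $G_j$ does not depend on $h_j$. One application of
Cauchy--Schwarz for each $j$ bounds the average over $h$ by the box norm; see
\cite[Appendix~B]{GT}.
\end{proof}

When computing box norms, we use that $\mathcal H$ is equidistributed, with
error $O(X^{-c})$, modulo ideals of norm $X^{o(1)}$. More precisely, this
holds in $\fg/\fa\fg$ whenever $\Nm\fa\le X^{o(1)}$.

\subsection{The joint distribution of residue symbols}\label{ssec:symbols}

Write $(M_j(v))=\ft_j\fm_j$, where $\ft_j$ is the part supported on primes of
norm at most $w$. Order all primes by norm, breaking ties in a fixed way. The
last prime of $\fm_j$ is its \emph{top} prime. Call $v$ \emph{good} if the
following conditions hold, the first four for every $j$.
\begin{enumerate}[(G1)]
\item $M_j(v)\ne0$ and $\fm_j$ is squarefree.
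\item The number of active primes of $M_j(v)$ is within $r^{2/3}$ of $r$, and
it has at most $r^{1/2}$ other prime factors.
\item $M_j(v)$ has fewer than $y^3$ big primes and at least one huge prime.
\item The part of $M_j(v)$ supported on small primes has norm at most
$z_2^{1/(10\#J)}$. The part supported on primes that are not huge has norm at
most $X^{1/(10\#J)}$.
\item No prime of norm above $w$ divides both coordinates of $v$.
\end{enumerate}

The \emph{listed} primes are the primes outside $S$ that divide some $M_j(v)$
or lie in the support of one of the constants $\kappa_i$. We refer to the
primes of $\fm_j$ by their positions in increasing order, and attach three
kinds of data to a good point.
\begin{itemize}
\item $\bA$ consists of the symbols $a(\fp,\fq)$ between active primes of
different forms.
\item $\bH=(\bH_l)_{l\in J}$, where $\bH_l$ consists of the symbols
$a(\fq,\fr)$ with $\fr$ a huge prime of $\fm_l$ other than the top one, and
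$\fq$ an active prime of another form.
\item $\bY$ records the ideals $\ft_j$, the $U$-component of each $M_j(v)$,
and the number of primes of each $\fm_j$ in each of the four ranges cut out by
$z_0,z_1,z_2$. For every small listed prime $\fq$, it also records
$[\alpha/\fq]$ in the following cases:
\begin{enumerate}[(a)]
\item $\alpha$ belongs to a fixed basis of $U$;
\item $\alpha=M_j(v)$, and $\fq$ is not a prime of $\fm_j$;
\item $\alpha=\varpi_\fr$, where $\fr$ is a listed prime that is neither
active nor top, except when $\fq$ is active and $\fr$ is huge.
\end{enumerate}
\end{itemize}
The value of $\bY$ determines the numbers $\#\bA$ and $\#\bH_l$ of entries in
the other data. The next result says that, given $\bY$, the law of $(\bA,\bH)$
is dominated by a constant multiple of the uniform law. What matters is that
the logarithm of this constant is linear in $\#J$.

\begin{proposition}\label{prop:symbols}
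For large $y$ and $X$, there is a set $\CV'$ of good points with
$\#(\CV\setminus\CV')\le e^{-y^2/2}\#\CV$ and with the following property.
Suppose that, for each value of $\bY$, we are given a set $\mathcal B_\bY$ of
values of $(\bA,\bH)$ of density at most $\beta$. Then
\[
 \#\{v\in\CV':(\bA,\bH)\in\mathcal B_\bY\}\le2\exp(y^7\#J)\,\beta\,\#\CV .
\]
\end{proposition}

\begin{proof}
Let $N(\cdot)$ count the good points with given data. Call a quantity
\emph{negligible} if it is $O(e^{-r^3/2}\#\CV)$.

\emph{Good points.}
By \eqref{eq:values}, the logarithms of the two norms in (G4) have means at
most $e^{O(y)}\log z_1$ and $e^{O(y)}\log z_2$. If $k$ is the number of big
primes of $M_j(v)$, then $2^k$ has mean at most $e^{O(y)}\varepsilon^{-2}$.
By Markov's inequality, (G3) and (G4) fail for a proportion at most
$e^{O(y)}\varepsilon$. Condition (G2) fails for a proportion $o(1)$, by the
Tur\'an--Kubilius inequality. Conditions (G1) and (G5) fail on a negligible
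set.

\emph{The block $\bA$.}
We claim that
\begin{equation}\label{eq:A}
 \sum_{\bY,\bA}\bigl|N(\bY,\bA)-p^{-\#\bA}N(\bY)\bigr|=o(\#\CV).
\end{equation}
Fix the numbers of primes in each range. For given $(\ft_j)$, the remaining
data lie in a space of dimension $O(r^2)$. For each $(\ft_j)$, choose a
character of this space that is nontrivial on $\bA$. By Fourier inversion, it
suffices to show that the absolute values of the resulting character sums have
a negligible total.

Say that the character involves $a(\fp,\fq)$ with coefficient $e\ne0$, where
$\fp\mid\fm_1$ and $\fq\mid\fm_2$. Drop (G5). Fix all primes that are not
huge, except for $\fp$ and $\fq$. This prescribes divisors $\fd_j\mid M_j(v)$,
whose product $\fg$ has norm at most $X^{1/10}$, and confines $v$ to a lattice
$\Lambda\supseteq\fg\CO^2$. The data $(\bY,\bA)$ contain no symbol between an
active prime and a huge prime. Hence, except on points that violate (G5), the
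summand equals $\varphi(v)\prod_jG_j(M_j(v))$, where $|G_j|\le1$ and
\[
 \varphi(v)=\sum_{\fp\mid M_1(v)}\ \sum_{\fq\mid M_2(v)}
 \alpha_\fp(v)\beta_\fq(v)\,\psi(e\,a(\fp,\fq)).
\]
Here $\fp$ and $\fq$ run over the active primes that do not divide $\fg$ and
fit the two vacant positions. The coefficients are bounded by $1$ and depend
only on $v\bmod\fp$ and $v\bmod\fq$, respectively. The functions $G_j$ impose
(G1)--(G4) and the prescribed shape of the factorization, and they carry the
symbols involving huge primes.

We apply Lemma~\ref{lem:box} with $I=J$. Expanding the box norm attaches
primes $\fp_\iota,\fq_\iota$ to each vertex $\iota$, each dividing an affine
form in $(h^0,h^1)$. The forms for $\fp_\iota$ and $\fp_{\iota'}$ coincide if
$\iota$ and $\iota'$ differ only in coordinate $1$. The same holds for the
$\fq_\iota$ and coordinate $2$. Any other two of the forms involve different
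sets of variables, so they are independent modulo every active prime.

Sort the terms by the pattern of equalities among the primes. The average over
$(h^0,h^1)$ factors over the distinct primes, and the factor at $\fp$ is at
most $1/\Nm\fp$ in absolute value. It is at most $1/\Nm\fp^2$ if $\fp$ is
attached to two independent forms. Such patterns contribute $r^{O(1)}/w$. In
any other pattern, the primes $\fp_0$ and $\fq_0$ at the zero vertex occur
together at no other vertex. Fixing the remaining primes, we can then apply
Lemma~\ref{lem:bilinear}. So the box norm is $O(w^{-c})$, and
\eqref{eq:lattices} gives \eqref{eq:A}.

\emph{A majorant for one block $\bH_l$.}
Order $J$, and put $\bY_l=(\bY,\bA,(\bH_j)_{j<l})$. Choose upper-bound sieve
weights $\nu(\fa)=\sum_{\fr\mid\fa}\lambda_\fr\ge0$, with $|\lambda_\fr|\le1$
and $\Nm\fr\le z_2^{1/20}$, such that $\nu=1$ on huge primes and
\[
 \sum_{\Nm\fa\le T}\nu(\fa)\ll_KT/\log z_2\qquad(T\ge z_2).
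\]
A \emph{decorated point} is a point $v$ that satisfies (G1)--(G4) for
$j\ne l$, together with a factorization
\[
 (M_l(v))=\ft_l\,\fp_1\cdots\fp_s\,\fa_0\fa_1\cdots\fa_k,\qquad k<y^3 .
\]
Here $\ft_l$ is supported on primes of norm at most $w$. The $\fp_i$ are
increasing primes with norm in $(w,z_2]$, and $\ft_l\fp_1\cdots\fp_s$ obeys
the bounds in (G2) and (G4). We define the data $\bY_l,\bH_l$ from this
factorization, treating the ideals $\fa_i$ as the huge primes and $\fa_0$ as
the top one.

Let $\fd_j$ be the product of $\ft_j$ and the small primes named in the
factorization of $M_j(v)$. We require that no prime of norm above $w$ divide
two of the $\fd_j$. Let $\ff$ be the product of $\fs$, the $\fd_j$, and the
primes in the supports of the constants $\kappa_i$. Then
$\Nm\ff\ll z_2^{1/10}$. The $\fa_i$ are arbitrary ideals prime to $\ff$ with
$\Nm\fa_i>z_2$.

Give a decorated point the weight $\prod_i\nu(\fa_i)$, and let $N^*(\cdot)$ be
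the weighted count. Every good point has a decoration of weight $1$ with the
same data, so $N(\bY_l,\bH_l)\le N^*(\bY_l,\bH_l)$. To bound the total weight,
use \eqref{eq:values} and sum over $\fa_0$ first. This gains a factor
$1/\log z_2$. The sum over $\ft_l\fp_1\cdots\fp_s$ costs $O_K(\log z_2)$, and
each other $\fa_i$ costs $O_K(1/\varepsilon)$. Hence
\begin{equation}\label{eq:mass}
 \sum_{\bY_l}N^*(\bY_l)\le\exp(y^6)\,\#\CV .
\end{equation}
We claim that
\begin{equation}\label{eq:H}
 \sum_{\bY_l,\bH_l}\bigl|N^*(\bY_l,\bH_l)-p^{-\#\bH_l}N^*(\bY_l)\bigr|=o(\#\CV).
\end{equation}

\emph{Moving a prime between two factors.}
As before, choose for each $(\ft_j)$ a character that is nontrivial on
$\bH_l$. Say that it involves $a(\fq,\fa_1)$. Fix all the $\fd_j$, which
define a lattice $\Lambda$. Fix also the big primes among the $\fp_i$ and the
ideals $\fa_2,\dots,\fa_k$. Open the two remaining sieve weights by writing
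$\fa_1=\fr\fa$ and $\fa_0=\fr'\fb$, and fix $\fr,\fr'$. Let $\fc$ be the
product of all fixed factors of $M_l(v)$. Up to a coefficient bounded by a
power of the divisor function of $\fc$, the remaining sum is
\[
 \Sigma(Z,Z')=\sum_{\Nm\fa>Z}\ \sum_{\Nm\fb>Z'}\chi(\fa)\chi_0(\fb)\,\Theta(\fa\fb),
 \qquad
 \Theta(\fa)=\sum_{\substack{v\in\CV\cap\Lambda\\(M_l(v))=\fc\fa}}\ \prod_{j\in J}G_j(M_j(v)).
\]
Here $Z,Z'\ge z_2^{19/20}$. The characters $\chi$ and $\chi_0$ are ray class
characters modulo $\ff$, and $\chi_0$ is principal. All $G_j$ are bounded by
$1$. The function $G_l$ is a character of the $U$-component of $M_l(v)$ and of
its symbols at small listed primes. It is unchanged when $M_l(v)$ is
multiplied by an element congruent to $1$ modulo $\ff$.

Put $\vartheta=e^{-r^3}$. Choose $E\in[w,2w]$ such that the primes with norm
in $(E,(1+\vartheta)E]$ have reciprocal sum at least $\vartheta^2$. Let
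$\mathcal E$ consist of those that do not divide $\ff$, and put
$\varkappa=\sum_{\fe\in\mathcal E}1/\Nm\fe$. Removing the $O(r)$ divisors of
$\ff$ changes the reciprocal sum by a factor $1+o(1)$. For $|c_\fe|\le1$, set
\[
 \rho(\fa)=\sum_{\fe\in\mathcal E}c_\fe\Bigl(\ind_{\fe\mid\fa}-\frac1{\Nm\fe}\Bigr).
\]
For fixed $\fb$ and any $Z\ge z_2^{9/10}$, we have
\begin{equation}\label{eq:insert}
 \sum_{\Nm\fa>Z}\rho(\fa)\chi(\fa)\Theta(\fa\fb)
 \ll w^{-c}\,\#\{v\in\CV\cap\Lambda:\fc\fb\mid M_l(v)\}.
\end{equation}
Indeed, the sum is empty unless $\fg=\fc\fb\ff$ has norm
$O(X^mz_2^{-4/5})$. In that case apply Lemma~\ref{lem:box} with
$I=J\setminus\{l\}$. Translation by $\fg\CO^2$ leaves
$\chi(\fa)G_l(M_l(v))$ unchanged, so only the box norm of $\rho$ matters. At
the vertices of a box, the events $\fe\mid\fa$ have probability $1/\Nm\fe$ and
are pairwise independent. A prime occurring at just one vertex therefore
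contributes $0$, and any other prime contributes $O(\Nm\fe^{-2})$. This proves
\eqref{eq:insert}. The same proof applies with the roles of $\fa$ and $\fb$
exchanged.

We now use \eqref{eq:insert} twice. Write $\approx$ for equality up to an
error that is negligible after division by $\varkappa$ and summation over all
fixed ideals. Then
\begin{align*}
 \varkappa\,\Sigma(Z,Z')
 &\approx\sum_{\fe\in\mathcal E}\ \sum_{\Nm(\fe\fa)>Z}\ \sum_{\Nm\fb>Z'}
   \chi(\fe\fa)\chi_0(\fb)\Theta(\fe\fa\fb)\\
 &\approx\sum_{\Nm\fa>Z/E}\ \sum_{\Nm\fb>Z'E}\chi(\fa)\chi_0(\fb)\Theta(\fa\fb)
   \sum_{\fe\in\mathcal E,\ \fe\mid\fb}\chi(\fe)\\
 &\approx\Bigl(\sum_{\fe\in\mathcal E}\frac{\chi(\fe)}{\Nm\fe}\Bigr)\,\Sigma(Z/E,Z'E).
\end{align*}
The first and third steps follow from \eqref{eq:insert} and
\eqref{eq:lattices}. The second step renames $\fe\fb$ as $\fb$ and adjusts the
two thresholds. The terms affected by the adjustment have $\Nm\fa$ or $\Nm\fb$
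in an interval of ratio $1+\vartheta$. On the support of the $G_j$, the point
$v$ determines $\fd_j$ for $j\ne l$. So \eqref{eq:values} bounds the total of
these terms by $\varkappa\vartheta(\log X)^{O(1)}\#\CV$.

It remains to sum the last line. When $\fq$ varies and the rest of the $\fd_j$
is fixed, $\chi(\fe)$ is $\psi(e\,a(\fq,\fe))$, with $e\ne0$, times a function
of $\fe$ alone, unless $\fe=\fq$. The condition that $\fq$ divide its form
reduces the number of lattice points by a factor $\asymp\Nm\fq$. By
Lemma~\ref{lem:bilinear} and \eqref{eq:lattices},
\[
 \sum_{(\fd_j)}\#(\CV\cap\Lambda)\,
 \Bigl|\sum_{\fe\in\mathcal E}\frac{\chi(\fe)}{\Nm\fe}\Bigr|^2\ll w^{-c}\#\CV .
\]
Bound $\Sigma(Z/E,Z'E)$ trivially by a divisor sum over $\CV\cap\Lambda$, and
apply Cauchy--Schwarz. This proves \eqref{eq:H}.

\emph{Conclusion.}
By \eqref{eq:A}, all but $o(\#\CV)$ good points satisfy
$N(\bY,\bA)\le2p^{-\#\bA}N(\bY)$. By \eqref{eq:H}, all but $o(\#\CV)$ satisfy
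$N(\bY_l,\bH_l)\le2p^{-\#\bH_l}N^*(\bY_l)$. By \eqref{eq:mass}, all but
$2\exp(y^6-y^7)\#\CV$ satisfy $2N^*(\bY_l)\le\exp(y^7)N(\bY_l)$. Let $\CV'$
consist of the good points that satisfy these inequalities for every $l$. On
$\CV'$, their product gives
\[
 N(\bY,\bA,\bH)\le2\exp(y^7\#J)\,p^{-\#\bA-\#\bH}N(\bY),
\]
and the proposition follows.
\end{proof}

\subsection{Classes that pass every test at the active primes}

The following lemma will identify the part of the Selmer group that is not
random.

\begin{lemma}\label{lem:generic}
For all but $o(X^{2m})$ points $x\in\CX$, the following holds. Let
$\gamma\in\BF_p^n$. Let $\eta\in\sK\otimes V$ be supported, outside $S$, on at
most $r$ inactive primes dividing $\prod_iL_i(x)$, whose product $\fr$ has
norm at most $X^{1/2}$. If $\xi_{\eta,\gamma}(x)\in\Sel_pE_x$, then
$(\eta,\gamma)\in\CN$.
\end{lemma}

\begin{proof}
Fix $(\eta,\gamma)\notin\CN$, and let $k$ be the number of primes of $\fr$.
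The divisibility condition puts $x$ in one of $n^k$ lattices of index
$\Nm\fr$. The inactive primes of norm at most $X$ have reciprocal sum
$O(\log r)$, so
\begin{equation}\label{eq:weights}
 \sum_{(\eta,\gamma)}n^k/\Nm\fr\le r^{O(1)}.
\end{equation}
By \eqref{eq:local}, the Selmer condition excludes a set of classes of $x$
modulo each active prime $\fq$, of density $\delta_\fq\ll1/\Nm\fq$. Since
$z_0=X^{o(1)}$, an upper-bound sieve leaves
$O(X^{2m}n^k\Nm\fr^{-1}\exp(-\sum\delta_\fq))$ points. It therefore suffices
to show that $\sum\delta_\fq\gg r$, apart from pairs of total weight $o(1)$ in
\eqref{eq:weights}.

If $\sum\gamma_ie_i\ne0$, choose $j$ such that the coefficient of
$[\lambda/\fq]$ in \eqref{eq:local} is nonzero. Then $\delta_\fq\gg1/\Nm\fq$
for every $\fq$. Otherwise some $\beta_j$ is nonzero. Put
$\chi(\fq)=\psi([\beta_j/\fq])$. Then $\delta_\fq\gg1/\Nm\fq$ whenever
$\chi(\fq)\ne1$, so we need only
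\[
 \sum_{\fq\text{ active}}\chi(\fq)/\Nm\fq=o(r).
\]
Suppose that $\beta_j$ involves only primes of norm at most $w$. Then $\chi$
has conductor of norm $O(\exp(r^5))$. It has odd order $p$, so its
$L$-function has no exceptional zero. The prime ideal theorem
\cite[Chapter~5]{IK}, applied above $\exp(r^{20})$, bounds the sum by
$O(\log r)$. If instead $\beta_j$ involves a prime of norm above $z_0$,
average over that prime. By Lemma~\ref{lem:bilinear}, the sum is then at most
$1$ outside a set of weight $O(w^{-c})$.
\end{proof}

\section{Joint coranks of coupled alternating matrices}\label{sec:rmt}

In this section the block $\bA$ is uniformly random and all other entries are
arbitrary. We compute the mixed moments of the coranks and then invert them.

Fix a finite set $J=J_1\sqcup\dots\sqcup J_n$ and a subset
$\Phi\subseteq J_1\times\dots\times J_n$. Let $(\Pi_j)_{j\in J}$ be disjoint
sets whose sizes are within $r^{2/3}$ of $r$. For $\fp,\fq$ in different sets,
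let $a(\fp,\fq)=a(\fq,\fp)$ be independent uniform elements of $\BF_p$. For
$g\in\Phi$, let $B_g$ be an alternating form on
\[
 \Xi_g=\Gamma_g\oplus\BF_p^{\Pi_{g_1}}\oplus\dots\oplus\BF_p^{\Pi_{g_n}},
 \qquad\dim\Gamma_g\le r^{2/3}.
\]
We assume that $B_g(\fp,\fq)=\omega_{ii'}\,a(\fp,\fq)$ for
$\fp\in\Pi_{g_i}$ and $\fq\in\Pi_{g_{i'}}$, and that the pairing of $\Gamma_g$
with $\Xi_g$ is deterministic. Then $\Gamma_g\cap\rad B_g$ is deterministic,
and so is the parity $\epsilon_g\in\{0,1\}$ of
\[
 Z_g=\dim\rad B_g-\dim(\Gamma_g\cap\rad B_g).
\]

Euler's identity gives
$\sum_s\pi_p(s)T^s=\prod_{j\ge0}(1+p^{-j}T)/(1+p^{-j})$. Put
$\pi_p^\epsilon(s)=2\pi_p(s)\ind_{s\equiv\epsilon\,(2)}$. Taking $T=\pm p^u$
shows that each $\pi_p^\epsilon$ is a probability measure with moments
\begin{equation}\label{eq:moments}
 \sum_s\pi_p^\epsilon(s)\,p^{us}=\prod_{i=1}^u(1+p^i).
\end{equation}

\begin{theorem}\label{thm:rmt}
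As $r\to\infty$, the total variation distance between the law of
$(Z_g)_{g\in\Phi}$ and $\bigotimes_g\pi_p^{\epsilon_g}$ tends to $0$,
uniformly in the deterministic entries.
\end{theorem}

\subsection{Mixed moments}

\begin{lemma}\label{lem:mixed}
For fixed integers $u_g\ge0$,
\[
 \Exp\prod_gp^{u_gZ_g}=\prod_g\prod_{i=1}^{u_g}(1+p^i)+O(p^{-r/2}).
\]
\end{lemma}

\begin{proof}
Passing to quotients, we may assume that $\Gamma_g\cap\rad B_g=0$. Let $U_g$
be a symplectic space of dimension $2u_g$. Extend the given basis vectors to a
basis of $\Xi_g$ by a basis of $\Gamma_g$. The identity
$\sum_{\xi,\xi'}\psi(B_g(\xi,\xi'))=\#\Xi_g\cdot\#\rad B_g$ gives
\[
 p^{u_gZ_g}=p^{-u_g\dim\Xi_g}\sum_c
 \psi\Bigl(\sum_{\alpha<\beta}B_g(\alpha,\beta)\langle c_\alpha,c_\beta\rangle\Bigr),
\]
where $c$ labels each basis vector by an element of $U_g$. Multiply over $g$.
Put $u=\sum u_g$, $\mathbf U=\bigoplus_gU_g$ and
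$\mathbf U_j=\bigoplus_{g\ni j}U_g$. An element $\fp\in\Pi_j$ now has a label
$c_\fp\in\mathbf U_j$, and the normalizing factor is $p^{-nur+O(r^{2/3})}$.

Let $T_j\subseteq\mathbf U_j$ be the span of the labels on $\Pi_j$, and let
$T^{(i)}=\bigoplus_{j\in J_i}T_j\subseteq\mathbf U$. The coefficient of
$a(\fp,\fq)$ in the phase is $\omega_{ii'}\langle c_\fp,c_\fq\rangle$. So the
expectation of a term vanishes unless
\[
 T^{(i)}\perp T^{(i')}\qquad\text{whenever }\omega_{ii'}\ne0 .
\]
The graph defined by $\omega_{ii'}\ne0$ is complete multipartite with $p+1$
equal parts. It is regular, connected and not bipartite. Summing
$\dim T^{(i)}+\dim T^{(i')}\le2u$ over its edges gives $\sum_j\dim T_j\le nu$.
Equality forces $T^{(i')}=(T^{(i)})^\perp$ on every edge, so all $T^{(i)}$
equal one Lagrangian subspace $T$. In that case $T$ is stable under projection
to each $\mathbf U_j$. The product of the projections for
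$j=g_1,\dots,g_n$ is the projection to $U_g$. Hence $T=\bigoplus_gT_g$ with
$T_g\subset U_g$ Lagrangian.

There are at most $p^{r\sum\dim T_j+O(r^{2/3})}$ labellings with given spans.
Those with $\sum\dim T_j<nu$ therefore contribute $O(p^{-r/2})$. For each
family $(T_g)$ we may, at the same cost, drop the requirement that the labels
on $\Pi_j$ span $\bigoplus_{g\ni j}T_g$. The sum then factors over $g$.

Write $U_g=T_g\oplus T_g'$ with $T_g'$ Lagrangian. A labelling for $g$ is a sum
$c+c'$ with $c\in\Xi_g\otimes T_g$ and $c'\in\Gamma_g\otimes T_g'$. Its phase
is $\sum_{\alpha,\beta}B_g(\alpha,\beta)\langle c_\alpha,c'_\beta\rangle$. The
sum over $c$ vanishes unless $c'\in(\Gamma_g\cap\rad B_g)\otimes T'_g=0$, and
it then equals $p^{u_g\dim\Xi_g}$. So each family $(T_g)$ contributes $1$. The
space $U_g$ has $\prod_{i\le u_g}(1+p^i)$ Lagrangian subspaces.
\end{proof}

\subsection{Truncated inversion}

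\begin{proof}[Proof of Theorem~\ref{thm:rmt}]
We use the truncated inversion of \cite[\S4]{XZ}, with base $Q=p^2$ in place
of $2$. Write $\gb Nk$ for the Gaussian binomial coefficient in base $Q$. For
$0\le a\le D$, put
\[
 P_{a,D}(N)=\sum_{k=a}^D(-1)^{k-a}Q^{\binom{k-a}2}\gb ka\gb Nk,\qquad
 R_D(N)=4Q^{D(D+1)/2}\gb N{D+1}.
\]
The $Q$-binomial theorem gives $P_{a,D}(N)=\ind_{N=a}$ for $N\le D$. For
$N>D$, Pascal's rule gives
\[
 |P_{a,D}(N)|=Q^{\binom{D-a+1}2}\gb Na\gb{N-a-1}{D-a}.
\]
Since $Q^{k(N-k)}\le\gb Nk\le2Q^{k(N-k)}$ for $k\le N$, we obtain
$|\ind_{N=a}-P_{a,D}(N)|\le R_D(N)$ for all $N$.

Put $N_g=(Z_g-\epsilon_g)/2$. For $D\ge\max_ga_g$,
\[
 \Bigl|\prod_g\ind_{N_g=a_g}-\prod_gP_{a_g,D}(N_g)\Bigr|\le\prod_g\bigl(1+R_D(N_g)\bigr)-1 .
\]
The functions $P_{a,D}(N_g)$ and $R_D(N_g)$ are polynomials in $p^{Z_g}$. By
Lemma~\ref{lem:mixed} and \eqref{eq:moments}, the expectations of their
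products converge to the values under the product measure. Under
$\pi_p^\epsilon$, the mean of $R_D$ is
\[
 \ll p^{D(D+1)-2(D+1)^2}\prod_{i=1}^{D+1}(1+p^i)\ll p^{-D^2/2}.
\]
Letting $r$ and then $D$ tend to infinity proves that every point probability
converges, uniformly in the deterministic entries. The limit is a probability
measure, so the convergence holds in total variation.
\end{proof}

\section{Proofs of the main results}\label{sec:proof}

\subsection{The distribution within a parity class}

\begin{proposition}\label{prop:conditional}
Let $f:\BZ\to[-1,1]$ have mean zero under both $\pi_p^0$ and $\pi_p^1$. Then
$\sum_{x\in\CX}f(s(x))=o(X^{2m})$.
\end{proposition}

\begin{proof}
Take $b=3C+3$, with $C$ as in Proposition~\ref{prop:systems}, and let
$0<\delta<1$. We first show that, if $y$ is large in terms of $\delta$, every
set $\CX'$ of $y$-rich points as in Section~\ref{sec:arith} satisfies
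\begin{equation}\label{eq:rich}
 \sum_{x\in\CX'}f(s(x))\le O(\delta X^{2m})\qquad(X\to\infty).
\end{equation}
Fix one class from Proposition~\ref{prop:systems} and a partition
$J=J_1\sqcup\dots\sqcup J_n$. Restrict the functions $\theta_v$ to
$J_1\times\dots\times J_n$.

\emph{The matrices.}
Let $v$ be good, and let $(x,D)$ map to $(v,g)$. The bad primes of colour $i$
and norm above $w$ are the primes of $\fm_{g_i}$. The other bad primes and
their colours are determined by $g$ and the $\ft_j$. In the natural basis of
$\Xi(x)$, replace the vector attached to the top prime of $\fm_{g_i}$ by
$\varpi_{\fm_{g_i}}\otimes e_i$. Let $\Pi_j$ be the set of active primes of
$\fm_j$, and let $\Gamma_g$ be spanned by the basis vectors that are not
attached to active primes.

Let $\mathcal Q_j$ consist of $\fm_j$ and its big primes other than the top
one. Let $\bF$ record the images in $\sK_S$ of $\varpi_\fa$ for
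$\fa\in\mathcal Q_j$. It also records $a(\fa,\fb)$ for $\fa\in\mathcal Q_j$
and $\fb\in\mathcal Q_l$, whenever $\{j,l\}$ occurs in the support of
$\theta_v$. These are the uncontrolled entries. By (G3), for given $\bY$ and
$\theta=\theta_v$ they take at most
\begin{equation}\label{eq:free}
 \exp\bigl(y^7(\#J+\pairs(\theta))\bigr)
\end{equation}
values.

By Proposition~\ref{prop:form}, the matrix of $B$ is determined by $g$, $\bY$,
$\bA$, $\bH$ and $\bF$. For the entries $a(\fm_j,\fq)$ with $\fq$ small, this
holds because they differ from $[M_j(v)/\fq]$ by the symbols of the
$U$-component and of the primes of $\ft_j$, all of which are in $\bY$. In
particular, $\bA$ enters only through the entries between active primes. For
fixed $\bY,\bH,\bF$ we are therefore in the setting of
Theorem~\ref{thm:rmt}.

\emph{Identification of $Z_g$.}
We claim that $Z_g=s(x)$ for all but $o(X^{2m})$ of the pairs $(x,D)$ with
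$v\in\CV'$. Suppose that $\xi\in\Gamma_g$ has a nonzero coefficient at a basis
vector attached to a huge prime, of colour $i$ say. Choose $i'$ with
$\omega_{ii'}\ne0$. For fixed $\bY$ and uniform $\bH$, the values
$B(\xi,\fq)$ with $\fq\in\Pi_{g_{i'}}$ are independent and uniform. They do
not depend on $\bF$. Since $\#\Gamma_g=p^{O(\sqrt r)}$, the probability that
they all vanish for some such $\xi$ is $o(1)$. By
Proposition~\ref{prop:symbols}, this happens for $o(\#\CV)$ points of $\CV'$.

For the other points, every element of $\Gamma_g\cap\Sel_pE_x$ has the form
treated in Lemma~\ref{lem:generic}. So, for almost all $x$, it comes from a
constant class. Conversely, constant classes that specialize into the Selmer
group land in $\Gamma_g$. They do so injectively, because the valuations at
the primes of the $\fm_{g_i}$ recover $\gamma$. Hence
$\dim(\Gamma_g\cap\rad B)=\sigma(x)$, as claimed.

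\emph{The union bound.}
Fix $\bY$, $\theta$ and $\bF$, and let $(\bA,\bH)$ be uniform. Under the
product measure of Theorem~\ref{thm:rmt}, the variables $f(Z_g)$ are
independent and have mean zero. Put $t_g=y^{-C}\theta(g)\in[0,1]$. Hoeffding's
lemma gives $\Exp\exp(\delta\sum t_gf(Z_g))\le\exp(\delta^2\sum t_g)$ under
that measure. By Markov's inequality and Theorem~\ref{thm:rmt}, the bound
\begin{equation}\label{eq:hoeffding}
 \sum_g\theta(g)f(Z_g)\le\delta\sum_g\theta(g)+y^{2C+1}\bigl(\#J+\pairs(\theta)\bigr)
\end{equation}
fails with probability at most
$\exp(-\delta y^{C+1}(\#J+\pairs(\theta)))+o(1)$.

Sum this over the values of $\bF$, using \eqref{eq:free}, and over the at most
$\exp(y^C)$ functions $\theta$. The number of terms is bounded as
$X\to\infty$. For each $\bY$, the values of $(\bA,\bH)$ for which
\eqref{eq:hoeffding} fails for \emph{some} $\theta$ and $\bF$ thus have
density at most $\exp(-y^8\#J)$. By Proposition~\ref{prop:symbols},
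\eqref{eq:hoeffding} holds, with the true values of $\theta_v$ and $\bF$, for
all but $2e^{-y^2/2}\#\CV$ points $v$. Each $v$ carries at most $e^{O(y)}$
pairs $(x,D)$, so the exceptional points carry at most $X^{2m}$ pairs in total.

Now sum over $v$, using Proposition~\ref{prop:systems}(i) and (iv). Average
over all partitions of $J$; each tuple is retained with the same probability
$n^{-n}$. Finally, sum over the $O(y)$ classes. The result is
\[
 2^{-nb}\#\CD\sum_{x\in\CX'}\bigl(f(s(x))-\delta\bigr)
 \le O\bigl(y^{3C+2}+y^{3C+2-b}\#\CD+y^{-1}\#\CD\bigr)X^{2m}.
\]
Since $b=3C+3$ and $\#\CD$ exceeds every power of $y$, this proves
\eqref{eq:rich}.

\emph{Removing the richness condition.}
As $y\to\infty$, the sum $\sum_{\fp\in\mathcal P_y}1/\Nm\fp$ has a positive
limit. So the $y$-rich points have density at least some $c_1>0$ for all large
$y$. The sets $\mathcal P_{y_k}$ for $y_k=y^{2^k}$ are disjoint, and the
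corresponding conditions are independent. Hence all but a proportion
$(1-c_1)^t$ of the points are rich at one of $y_1,\dots,y_t$. The points that
are first rich at $y_k$ are defined by congruences modulo $P(y_k)$, and
\eqref{eq:rich} applies to them. Therefore
\[
 \limsup_{X\to\infty}X^{-2m}\sum_{x\in\CX}f(s(x))\le O\bigl(t\delta+(1-c_1)^t\bigr).
\]
Let $\delta\to0$ and then $t\to\infty$, and repeat the argument with $-f$.
\end{proof}

\subsection{Parity}

For $\alpha\in\CO\setminus\{0\}$, let $\lambda(\alpha)$ be $-1$ raised to the
number of prime ideal factors of $\alpha$, counted with multiplicity. We use
the following theorem of Sun \cite[Theorem~1.12]{Sun}. Identify $\CO$ with
$\BZ^m$ by an integral basis. Let $\chi$ be a multiplicative function on $\CO$
that is bounded by $1$ and \emph{aperiodic}: its sum over the part of any
$m$-dimensional arithmetic progression in $[-X,X]^m$ is $o(X^m)$, uniformly in
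the progression. Then $\|\chi\|_{U^d([X]^m)}\to0$ for every $d\ge2$.

\begin{lemma}\label{lem:parity}
One has $\sum_{x\in\CX}(-1)^{s(x)}=o(X^{2m})$.
\end{lemma}

\begin{proof}
We first check that $\lambda$ is aperiodic. Progressions with a large step are
sparse. So it suffices to treat $\sum\lambda(\alpha)F(\alpha/X)$ over a fixed
congruence class, with $F$ continuous and compactly supported in
$(K\otimes\mathbb R)^\times$. Remove the common factor of the class and its
modulus, and group the $\alpha$ by the ideals that they generate. The
resulting weight on ideals is uniformly approximated by finite sums of terms
$\chi(\fa)F_1(\Nm\fa/X^m)$, with $\chi$ a unitary Hecke character. Finally,
$\sum_{\Nm\fa\le T}\lambda(\fa)\chi(\fa)=o(T)$, because
$L(2s,\chi^2)/L(s,\chi)$ is holomorphic on $\Re s\ge1$.

By Sun's theorem, applied in each orthant, all Gowers norms of $\lambda$ on
$[-X,X]^m$ tend to $0$. The forms $L_i$ are pairwise nonproportional. The
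generalized von Neumann inequality, that is, Cauchy--Schwarz along the kernels
of $L_2,\dots,L_n$, therefore gives
\begin{equation}\label{eq:chowla}
 \sum_x\prod_{i=1}^n\lambda(L_i(x))=o(X^{2m})
\end{equation}
over the points of $X\Omega$ in any fixed congruence class.

By Proposition~\ref{prop:form}, $s(x)$ is congruent modulo $2$ to
$\dim\overline W-\sigma$ plus the number of bad primes. Hence
$(-1)^{s(x)}=\pm\prod_i\lambda(L_i(x))\prod_\fp\epsilon_\fp(x)$, where each
sign $\epsilon_\fp$ is $\fp$-adically locally constant away from the zeros of
the $L_i$. For $\fp\notin S$, this sign is $1$ unless $\fp$ divides $x$ or
$\fp^2$ divides some $L_i(x)$. Outside a set of arbitrarily small upper
density, $\prod_\fp\epsilon_\fp$ thus agrees with a periodic function. The
lemma follows from \eqref{eq:chowla}.
\end{proof}

\subsection{Ordering by height}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
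Apart from a set of arbitrarily small density, any congruence class is a
finite union of classes on which $W$ and $\sigma$ are constant. On each of
them, apply Proposition~\ref{prop:conditional} to
\[
 f(k)=\ind_{k=s}-2\pi_p(s)\ind_{k\equiv s\,(2)}.
\]
Together with Lemma~\ref{lem:parity}, this shows that $s(x)=s$ with density
$\pi_p(s)$.

For the second assertion, we represent the points of $\mathbb P^1(K)$ as in
Schanuel's count \cite{Schanuel}. The coordinates of $x$ generate one of a
fixed set of ideal class representatives, and $x$ lies in a fundamental domain
for the units. Write $j=F/G$ with coprime binary forms. The finite part of the
height of $j(x)$ depends only on the representative and on $x$ modulo a fixed
ideal. The archimedean part is continuous and homogeneous.

The points of bounded height thus form a finite union of sets of the following
kind: a dilate of a bounded Jordan measurable region, intersected with a
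congruence class, and subject to coprimality at all remaining primes. The
region can be approximated by boxes. Omitting the coprimality conditions at
primes of norm above $T$ changes the density by $O(1/T)$. So the first
assertion implies the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Only finitely many points of $X(p)$ have $j\in\{0,1728,\infty\}$. Every other
curve with $E[p]\subseteq E(K)$ corresponds to exactly
$\#\mathrm{PSL}_2(\BF_p)$ rational points. Now apply
Theorem~\ref{thm:general} and Proposition~\ref{prop:constant}.
\end{proof}

\begin{remark}[Scope and related results]
The proof gives no rate of convergence. It also does not determine the moments
of $\#\Sel_pE$, which can be dominated by rare curves: in the family over
$\BQ$ with $E[3]\cong\BZ/3\BZ\oplus\mu_3$, the average size of $\Sel_3E$ is
unbounded \cite{KS}. That family is not covered here. Two of its cusps are
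irrational, and Proposition~\ref{prop:systems} requires all cusps to be
defined over the ground field.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BSW} M.~Bhargava, A.~Shankar and X.~Wang,
\emph{Geometry-of-numbers methods over global fields II: Coregular
representations}, arXiv:2604.16978.

\bibitem{Fisher} T.~Fisher, \emph{The Cassels--Tate pairing and the Platonic
solids}, J. Number Theory \textbf{98} (2003).

\bibitem{FIMR} J.~Friedlander, H.~Iwaniec, B.~Mazur and K.~Rubin, \emph{The
spin of prime ideals}, Invent. Math. \textbf{193} (2013).

\bibitem{GT} B.~Green and T.~Tao, \emph{Linear equations in primes}, Ann. of
Math. \textbf{171} (2010).

\bibitem{HB} D.~R. Heath-Brown, \emph{The size of Selmer groups for the
congruent number problem, II}, Invent. Math. \textbf{118} (1994).

\bibitem{IK} H.~Iwaniec and E.~Kowalski, \emph{Analytic number theory},
Amer. Math. Soc., 2004.

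\bibitem{Kane} D.~Kane, \emph{On the ranks of the $2$-Selmer groups of twists
of a given elliptic curve}, Algebra Number Theory \textbf{7} (2013).

\bibitem{Katai} I.~K\'atai, \emph{A remark on a theorem of H.~Daboussi}, Acta
Math. Hungar. \textbf{47} (1986).

\bibitem{KM} N.~Katz and B.~Mazur, \emph{Arithmetic moduli of elliptic
curves}, Princeton Univ. Press, 1985.

\bibitem{KMR} Z.~Klagsbrun, B.~Mazur and K.~Rubin, \emph{A Markov model for
Selmer ranks in families of twists}, Compos. Math. \textbf{150} (2014).

\bibitem{Klein} F.~Klein, \emph{Vorlesungen \"uber das Ikosaeder}, Teubner,
1884.

\bibitem{KPS} P.~Koymans, C.~Pagano and E.~Sofos, \emph{Elliptic fibrations
and $3\cdot2^k$}, preprint, 2024.

\bibitem{KScubes} P.~Koymans and A.~Smith, \emph{Sums of rational cubes and
the $3$-Selmer group}, arXiv:2405.09311.

\bibitem{KS} P.~Koymans and A.~Smith, \emph{Tamagawa ratios and unbounded
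Selmer moments}, arXiv:2606.31649.

\bibitem{PR} B.~Poonen and E.~Rains, \emph{Random maximal isotropic subspaces
and Selmer groups}, J. Amer. Math. Soc. \textbf{25} (2012).

\bibitem{Schanuel} S.~Schanuel, \emph{Heights in number fields}, Bull. Soc.
Math. France \textbf{107} (1979).

\bibitem{Smith} A.~Smith, \emph{The distribution of $\ell^\infty$-Selmer
groups in degree $\ell$ twist families II}, arXiv:2207.05143.

\bibitem{Sun} W.~Sun, \emph{Sarnak's conjecture for nilsequences on arbitrary
number fields and applications}, Adv. Math. \textbf{415} (2023);
arXiv:1902.09712.

\bibitem{SD} P.~Swinnerton-Dyer, \emph{The effect of twisting on the
$2$-Selmer group}, Math. Proc. Cambridge Philos. Soc. \textbf{145} (2008).

\bibitem{Tao} T.~Tao, \emph{The logarithmically averaged Chowla and Elliott
conjectures for two-point correlations}, Forum Math. Pi \textbf{4} (2016).

\bibitem{XZ} Y.~Xu and X.~Zhu, \emph{Asymptotic independence of class-group
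$4$-ranks in correlated pairs of imaginary quadratic fields}, arXiv preprint,
2026.

\end{thebibliography}

\end{document}
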